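# Steady three-dimensional internal gravity waves without surface tension or mean shear

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth, doubly periodic, genuinely three-dimensional waves traveling along the interface between two irrotational fluids, with gravity as the only restoring force and with no mean shear. Such waves exist for every stable pair of densities, all finite depths, and every period lattice. For non-resonant lattices they form smooth families over an open set of amplitudes. In contrast to the theory of surface gravity waves, no Diophantine condition is needed. We also show that every nondegenerate even two-dimensional wave, of any amplitude, is a limit of three-dimensional waves. The proofs rest on the observation that, at a non-flat wave, the term responsible for the Kelvin–Helmholtz instability makes the linearized problem hypoelliptic and removes the small divisors.

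*Mathematics Subject Classification:* 35Q35; 76B55, 35H20, 35B32.

## 1. Introduction

This paper is concerned with waves of permanent form between two homogeneous ideal fluids confined by a flat bed and a rigid lid. We look for profiles which are periodic in two horizontal directions and constant in none. There is no interfacial tension, and in our main result there is no mean shear between the layers.

Two-dimensional waves in this geometry have a rich theory. Matioc [15] constructed periodic waves with constant vorticities and a critical layer attached to the interface. She also proved that, without surface tension, the profile is real-analytic provided the two fluids do not stagnate at the same point of the interface. Under that condition the planar problem is elliptic. In three dimensions, ellipticity is lost wherever the two interfacial velocities are parallel, and a wave without mean shear always has such points. Since nonzero constant vorticity severely restricts three-dimensional flows [4], we take both layers to be irrotational.

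With surface tension, doubly periodic surface waves were obtained by Reeder and Shinbrot [17] and by Craig and Nicholls [6]; see [2, 9] for recent developments. The corresponding internal waves were constructed by Nilsson [16] and, on Beltrami flows, by Seth [19]. Without surface tension the linearization at the flat state has small divisors. For a single fluid, Iooss and Plotnikov [11, 12] overcame this difficulty under Diophantine conditions, for Cantor-type sets of amplitudes. For two fluids there are formal expansions and computations [1], but to our knowledge no existence theorem. The one-fluid analysis does not carry over, because the slip between the fluids adds a term of the highest order to the linearized operator.

We prove in Theorem 3.4 that **every period lattice carries genuinely three-dimensional internal gravity waves without mean shear**. Apart from countably many angles between the two basic wave vectors, we obtain a smooth family parametrized by an **open set** of pairs of amplitudes. Theorem 4.1 shows that three-dimensional waves also bifurcate from planar waves of **arbitrary amplitude**. These are interfacial counterparts of the skew waves which Saffman and Yuen [18] found in a weakly nonlinear model for surface waves.

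The slip term is what makes these results possible. The linearized operator is a sum of squares of two operators of order $1/2$, one for each fluid, minus the Rayleigh–Taylor coefficient $a$. Where the two velocities are parallel, the sum of squares behaves like a harmonic oscillator with levels $\tau,3\tau,5\tau,\dots$. Here $\tau$ is determined by the Lie bracket of the two velocity fields. If $a$ avoids these levels, the operator is Fredholm on smooth functions, and this property survives perturbation. We therefore bifurcate from non-flat planar waves, at which $\tau>0$.

The elliptic character of the two-dimensional Kelvin–Helmholtz problem with nonvanishing slip is known from the work of Lebeau, Kamotski and Wu, surveyed in [3]. The oscillator criterion for hypoellipticity is classical [7, 10], and our proof of it follows the idea of concatenations in [21]. We give the proof because we need estimates which are uniform in the wave.

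The admissible size of the second amplitude in our families depends on the first, and we give no lower bound for it. Mirror-symmetric diamond waves are not covered, see Remark 2.3.

Section 2 reduces the problem to the interface and proves the basic estimate. Section 3 derives a finite-dimensional reduction and proves the main result. Section 4 treats waves of arbitrary amplitude.

## 2. The interface equation and a regularity result

Fix densities $\rho_1>\rho_2>0$ and depths $h_1,h_2\in(0,\infty)$, and put $g':=g(\rho_1-\rho_2)$, where $g>0$ is the constant of gravity. With $x\in\mathbb R^2$ horizontal and $y$ vertical, the fluids occupy
$$\Omega_1=\{-h_1<y<\eta(x)\},\qquad \Omega_2=\{\eta(x)<y<h_2\}.$$
A period lattice is specified by a basis $k_1,k_2$ of its dual lattice. Periodic functions are regarded as functions of $\theta=(k_1\cdot x,k_2\cdot x)\in\mathbb T^2$, with $\mathbb T=\mathbb R/2\pi\mathbb Z$. The horizontal gradient is then $\nabla=k_1\partial_{\theta_1}+k_2\partial_{\theta_2}$.

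In the frame of the wave the velocity potentials are $\Phi_j=U_j\cdot x+\varphi_j$, with $U_j\in\mathbb R^2$ and $\varphi_j$ periodic. The steady Euler equations become
$$
\begin{cases}
\Delta_{x,y}\Phi_j=0&\text{in }\Omega_j,\\
\partial_y\Phi_j=0&\text{on the bed }(j=1)\text{ and the lid }(j=2),\\
\partial_y\Phi_j=\nabla\Phi_j\cdot\nabla\eta&\text{on }y=\eta,\\
\frac{\rho_1}2|\nabla_{x,y}\Phi_1|^2-\frac{\rho_2}2|\nabla_{x,y}\Phi_2|^2+g'\eta=Q&\text{on }y=\eta,
\end{cases}\tag{2.1}
$$
for some constant $Q$. The *mean shear* is $U_1-U_2$. If $U_1=U_2=U$, the wave travels with velocity $-U$ through fluids with no mean current. A wave is *genuinely three-dimensional* if $e\cdot\nabla\eta\not\equiv0$ for every $e\in\mathbb R^2\setminus\{0\}$.

We write $\langle\cdot,\cdot\rangle$ for the $L^2$ product with normalized measure, $\|\cdot\|_s$ for Sobolev norms, and $|\cdot|_r$ for Hölder norms. We fix $r=7/2$. A *state* is a pair $u=(\eta,p)$ with $-h_1<\eta<h_2$ and $p=(k_1,k_2,U_1,U_2)$. Unless we say otherwise, $\eta$ is smooth and neighborhoods refer to the $C^\infty$ topology.

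For a given state, the first three equations of (2.1) determine $\Phi_j$ up to a constant. Let $\Pi_0$ be the operator which subtracts the mean. Then (2.1) is equivalent to
$$F(\eta,p):=-\Pi_0\Big[\tfrac{\rho_1}2|\nabla_{x,y}\Phi_1|^2-\tfrac{\rho_2}2|\nabla_{x,y}\Phi_2|^2+g'\eta\Big]_{y=\eta}=0.\tag{2.2}$$
The map $F$ commutes with translations and with $\theta\mapsto-\theta$. We set
$$V_j:=\nabla\Phi_j|_{y=\eta},\qquad X_j:=V_j\cdot\nabla,\qquad X_j^*\zeta=-\operatorname{div}(V_j\zeta).$$

Let $s_1=1$ and $s_2=-1$. The Neumann–Dirichlet operator $R_j$ assigns to $f$ the mean-zero trace of the periodic harmonic function $\varphi$ in $\Omega_j$ with $s_j(\partial_y-\nabla\eta\cdot\nabla)\varphi=\Pi_0f$ on the interface and $\partial_y\varphi=0$ on the wall. It is symmetric and nonnegative. We use two standard facts.

**(A)** The maps $u\mapsto F,V_j\in C^{r-1}$ and $u\mapsto R_j\in\mathcal L(L^2,H^1)$ are real-analytic for $\eta\in C^r$. Indeed, after flattening the layers as in [15], they are obtained from uniquely solvable elliptic problems whose coefficients are analytic in $u$.

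**(B)** Let $\Psi^s$ denote the pseudodifferential operators of order $s$ and type $(1,0)$. As the inverse of the Dirichlet–Neumann operator [14], $R_j$ belongs to $\Psi^{-1}$ and has principal symbol $1/\lambda$, where
$$\lambda(x,\xi)=\sqrt{(1+|\nabla\eta|^2)|\xi|^2-(\nabla\eta\cdot\xi)^2}.$$
The bounds for its symbol and remainder involve only derivatives of the coefficients and ellipticity constants. Hence $R_j$ is bounded in $\Psi^{-1}$ on compact sets of states.

The following linearization formula is familiar from stability theory, cf. [13, 20].

**Lemma 2.1.** *At every state $\partial_\eta F=\Pi_0L$, where $L$ is the symmetric operator*
$$L=\rho_1X_1R_1X_1^*+\rho_2X_2R_2X_2^*-a,\qquad a=g'+\rho_1X_1^2\eta-\rho_2X_2^2\eta.\tag{2.3}$$

*Proof.* Let $\dot\Phi_j$ be the variation of $\Phi_j$, at fixed $(x,y)$, caused by a variation $\zeta$ of $\eta$. Differentiating the kinematic condition and using Laplace's equation gives
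$$(\partial_y-\nabla\eta\cdot\nabla)\dot\Phi_j=\operatorname{div}(V_j\zeta)\qquad\text{on }y=\eta.$$
The trace of $\dot\Phi_j$ is therefore $-s_jR_jX_j^*\zeta$ plus a constant. The velocity is tangent to the interface, and its vertical component there is $X_j\eta$. Hence the variation of $\frac12|\nabla_{x,y}\Phi_j|^2$ on the interface equals
$$\nabla_{x,y}\Phi_j\cdot\nabla_{x,y}\dot\Phi_j+\zeta\,\nabla_{x,y}\Phi_j\cdot\nabla_{x,y}\partial_y\Phi_j=-s_jX_jR_jX_j^*\zeta+\zeta X_j^2\eta.$$
Substitution in (2.2) proves the claim. ∎

The operator $L$ has order one. It fails to be elliptic on
$$\Sigma:=\{(x,\xi):\ \xi\ne0,\ V_1\cdot\xi=V_2\cdot\xi=0\}.$$
With $[V_1,V_2]$ denoting the Lie bracket, we define on $\Sigma$
$$\tau:=\sqrt{\rho_1\rho_2}\;\frac{|\xi\cdot[V_1,V_2]|}{\lambda}.$$
Our substitute for ellipticity is the condition
$$\tau>0\quad\text{and}\quad a/\tau\notin\{1,3,5,\dots\}\qquad\text{at every point of }\Sigma.\tag{H}$$

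Let $B_j\in\Psi^{1/2}$ be the symmetric part of a fixed quantization of
$$b_j:=\sqrt{\rho_j}\,\lambda^{-1/2}\,V_j\cdot\xi,$$
cut off near $\xi=0$. We introduce the state-dependent norms
$$\|\zeta\|_+^2:=\|\zeta\|_0^2+\|B_1\zeta\|_0^2+\|B_2\zeta\|_0^2,\qquad \|f\|_-:=\sup_{0\ne\psi\in C^\infty}\frac{|\langle f,\psi\rangle|}{\|\psi\|_+}.$$
Note that $\|f\|_-\le\|f\|_0$ and $\|B_jf\|_-\le\|f\|_0$.

**Theorem 2.2.** *Assume that the state $u_*$ satisfies* (H). *There is a constant $C$ such that, for all $u$ in a neighborhood of $u_*$ and all smooth $\zeta$,*
$$\|\zeta\|_+\le C\big(\|L\zeta\|_-+\|\zeta\|_{-1}\big),\tag{2.4}$$
$$\|[\partial_{\theta_i},L]\zeta\|_-\le C\|\zeta\|_{1/2},\qquad i=1,2.\tag{2.5}$$
*For these $u$, every distribution $\zeta$ with $L\zeta\in C^\infty$ is smooth.*

**Remark 2.3.** Let $\phi_j$ be the trace of $\Phi_j$. The vectors $V_1,V_2$ are linearly dependent exactly where $\det(\nabla\phi_1,\nabla\phi_2)=0$. This determinant has mean $\det(U_1,U_2)$, so $\Sigma$ is never empty when $U_1=U_2$. Condition (H) fails at the flat state without shear. It also fails if the flow has a vertical plane of mirror symmetry to which both velocities are tangent, since $\tau=0$ on that plane.

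*Proof of Theorem 2.2.* It suffices to prove the estimates uniformly along the tail of an arbitrary sequence of states converging to $u_*$. By (B), all operators below then range over bounded subsets of the indicated classes, and their principal symbols converge. We write $\Sigma_*$ for the set $\Sigma$ at $u_*$. The phrase "near $\Sigma_*$" means on a fixed conic neighborhood of it.

*Step 1: negligible terms.* Let $H:=B_1^2+B_2^2$ and
$$\mathcal N:=B_1\Psi^{-1/2}+B_2\Psi^{-1/2}+\Psi^{-1}=\Psi^{-1/2}B_1+\Psi^{-1/2}B_2+\Psi^{-1}.$$
Put $\nu(\zeta):=\|\zeta\|_{-1/2}+\sum_j\|B_j\zeta\|_{-1/2}$. For $E\in\mathcal N$ we have
$$\|E\zeta\|_-\lesssim\|\zeta\|_{-1/2},\qquad\|E\zeta\|_0\lesssim\nu(\zeta).\tag{2.6}$$
By interpolation, for every $\epsilon>0$,
$$\nu(\zeta)\le\epsilon\|\zeta\|_++C_\epsilon\|\zeta\|_{-1}.\tag{2.7}$$

The identity $[B^2,J]=2B[B,J]+[[B,J],B]$ shows that
$$[H,J]\in B_1\Psi^{s-1/2}+B_2\Psi^{s-1/2}+\Psi^{s-1}\qquad\text{for }J\in\Psi^s.\tag{2.8}$$
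In particular $[H,\Psi^0]\subset\mathcal N$. An operator of order zero whose principal symbol $e$ vanishes near $\Sigma_*$ also lies in $\mathcal N$, because
$$e=\sum_j\frac{eb_j}{b_1^2+b_2^2}\,b_j.$$

Choose a symmetric $\Gamma\in\Psi^{-1/2}$ with principal symbol $\lambda^{-1/2}$. Then
$$R_j-\Gamma^2\in\Psi^{-2},\qquad i\sqrt{\rho_j}\,\Gamma X_j^*-B_j\in\Psi^{-1/2},\qquad X_j\in B_j\Psi^{1/2}+\Psi^0.$$
It follows that
$$L-(H-a)\in\mathcal N.\tag{2.9}$$
In particular $L-H\in\Psi^0$, so (2.8) holds for $L$ as well. Thus
$$\|[L,J]\zeta\|_-\lesssim\|\zeta\|_{s-1/2}\qquad\text{for }J\text{ bounded in }\Psi^s,\tag{2.10}$$
which contains (2.5).

*Step 2: a chain of operators.* The symmetric operator $T:=i[B_1,B_2]$ has order zero. Its principal symbol $t$ is the Poisson bracket of $b_1$ and $b_2$, so $|t|=\tau$ on $\Sigma$. By (H), $\Sigma_*$ splits into two disjoint closed cones $\Sigma^\pm$ on which $\pm t>0$.

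Fix symmetric $\chi_\pm\in\Psi^0$ whose principal symbols equal $1$ near $\Sigma^\pm$ and $0$ near $\Sigma^\mp$. Let $\Theta$ be the symmetric part of $(\chi_+-\chi_-)T$. Its principal symbol is $|t|$ near $\Sigma_*$. We claim that the operators $P_m:=H-a+2m\Theta$ satisfy
$$\|\zeta\|_+\lesssim\|P_m\zeta\|_-+\|\zeta\|_{-1}\tag{2.11}$$
for every integer $m\ge0$.

If $m$ is large, then $2m\Theta-a$ differs by an element of $\mathcal N$ from an operator whose principal symbol is at least $2$ everywhere. Gårding's inequality and (2.6) give
$$\|\zeta\|_+^2\le\langle P_m\zeta,\zeta\rangle+C\|\zeta\|_{-1/2}\|\zeta\|_+.$$
By (2.7), this proves (2.11) for large $m$.

*Step 3: descent.* Assume (2.11) for $m+1$. The operators $Z_\pm:=B_1\mp iB_2$ satisfy $Z_\pm^*Z_\pm=H\mp T$ and $Z_\pm Z_\pm^*=H\pm T$. Therefore
$$Z_\pm P_m\in(P_m\pm2T)Z_\pm+\Psi^{-1/2}.$$
The principal symbol of $(\Theta\mp T)\chi_\pm$ vanishes near $\Sigma_*$, so Step 1 gives
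$$P_{m+1}\chi_\pm Z_\pm\in\chi_\pm Z_\pm P_m+\mathcal NZ_\pm+\Psi^{-1/2}.$$
We apply the induction hypothesis to $\chi_\pm Z_\pm\zeta$. Since $\|\chi_\pm Z_\pm f\|_-\lesssim\|f\|_0$, we obtain
$$\|\chi_\pm Z_\pm\zeta\|_+\lesssim\|P_m\zeta\|_0+\nu(\zeta).\tag{2.12}$$

On the other hand,
$$\sum_\pm Z_\pm^*\chi_\pm Z_\pm\in(\chi_++\chi_-)P_m+A_m+\mathcal N,\qquad A_m:=(\chi_++\chi_-)(a-2m\Theta)-\Theta.$$
Hence $\|A_m\zeta\|_0$ is bounded by the right-hand side of (2.12). Near $\Sigma_*$ the principal symbol of $A_m$ is $a-(2m+1)|t|$, which is bounded away from zero by (H). So $1\in\Psi^0A_m+\mathcal N$, and $\|\zeta\|_0$ obeys the same bound. Using $\|\zeta\|_+^2\le\langle P_m\zeta,\zeta\rangle+C\|\zeta\|_0^2$ and (2.7), we get
$$\|\zeta\|_+\lesssim\|P_m\zeta\|_0+\|\zeta\|_{-1}.\tag{2.13}$$
Since $P_m$ has order one, Friedrichs' lemma extends (2.13) to all $\zeta\in L^2$ with $P_m\zeta\in L^2$.

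It remains to weaken the norm on the right. Choose $C_0$ so that $P_m+C_0$ is coercive for $\|\cdot\|_+$. Given a smooth $\zeta$, the Lax–Milgram theorem provides $w$ with
$$(P_m+C_0)w=P_m\zeta,\qquad\|w\|_+\lesssim\|P_m\zeta\|_-.$$
Then $P_m(\zeta-w)=C_0w\in L^2$, and (2.13) applied to $\zeta-w$ gives (2.11). After finitely many steps we reach $m=0$. Now (2.4) follows from (2.6), (2.7) and (2.9).

*Step 4: regularity.* Fix $u$, and let $\zeta\in H^{s-1/2}$ with $L\zeta$ smooth. Take $\chi\in C_c^\infty$ equal to $1$ near the origin. The smoothing operators $J_\epsilon=\langle D\rangle^s\chi(\epsilon D)$ are bounded in $\Psi^s$. By (2.4) and (2.10),
$$\|J_\epsilon\zeta\|_0\lesssim\|L\zeta\|_s+\|\zeta\|_{s-1/2}$$
uniformly in $\epsilon$. Thus $\zeta\in H^s$, and iteration shows that $\zeta$ is smooth. ∎

## 3. Finite-dimensional reduction and the main result

Let $\mathcal X$ be the space of smooth real functions on $\mathbb T^2$ which have mean zero and satisfy $\eta(-\theta)=\eta(\theta)$. The map $F(\cdot,p)$ preserves $\mathcal X$.

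The map $F$ loses one derivative, which (2.4) does not recover. We therefore use the Nash–Moser theorem in the following form [8, Theorems II.3.1.1 and III.1.1.1]: *a smooth tame map between tame Fréchet spaces has a smooth local inverse if its derivative is bijective throughout a neighborhood and the family of inverses is continuous and tame.*

**Proposition 3.1.** *Let $u_*=(\eta_*,p_*)$, with $\eta_*\in\mathcal X$, satisfy* (H). *Let $\Pi$ be the orthogonal projection onto a finite-dimensional space $N\subset\mathcal X$, and set*
$$\mathcal X':=\mathcal X\cap N^\perp,\qquad M(u):=(1-\Pi)\partial_\eta F(u)|_{\mathcal X'}.$$
*Assume that $(1-\Pi)F(u_*)=0$ and that $M(u_*)$ is injective. Then $M(u)$ is bijective for all nearby states with $\eta\in\mathcal X$. Among these states, the solutions of $(1-\Pi)F(\eta,p)=0$ are exactly*
$$\eta=z+w(z,p),$$
*where $w$ is a smooth $\mathcal X'$-valued map, defined for $z\in N$ near $\Pi\eta_*$ and $p$ near $p_*$.*

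*Proof. Step 1: tameness of $F$.* By translation invariance, $\partial_\theta^\beta F(\eta,p)$ is a sum of terms
$$\partial_\eta^iF(\eta,p)[\partial^{\beta_1}\eta,\dots,\partial^{\beta_i}\eta],\qquad\beta_1+\dots+\beta_i=\beta.$$
By (A) and Cauchy's estimates, each $\partial_\eta^iF$ is bounded on a $C^r$ ball which does not depend on $i$. Interpolation gives
$$|\partial_\theta^\beta F|_{r-1}\le C_\beta(1+|\eta|_{r+|\beta|}).$$
The derivatives of $F$, regarded as functions of $u$ and of the increments, are again analytic and commute with translations. The same argument applies to them, so $F$ is smooth tame.

The argument also applies to the analytic map $u\mapsto L\in\mathcal L(H^1,L^2)$, on which translations act by conjugation. The iterated commutators $L^{(\beta)}$ of $\partial_\theta$ with $L$ therefore satisfy
$$\|L^{(\beta)}\zeta\|_0\le C_\beta(1+|\eta|_{r+|\beta|})\|\zeta\|_1.\tag{3.1}$$
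From now on we work in a neighborhood on which $|\eta|_{r+2}$ is bounded and Theorem 2.2 applies.

*Step 2: bijectivity.* For $\zeta\in\mathcal X'$, the difference $L\zeta-M\zeta$ is the projection of $L\zeta$ onto $N\oplus\mathbb R$. Since $L$ is symmetric, every Sobolev norm of this difference is $O(\|\zeta\|_{-1})$. Thus (2.4) gives $\|\zeta\|_0\lesssim\|M\zeta\|_0+\|\zeta\|_{-1}$. On a smaller neighborhood we even have
$$\|\zeta\|_0\le C\|M(u)\zeta\|_0.\tag{3.2}$$
Otherwise there are $u_i\to u_*$ and $\zeta_i\in\mathcal X'$ with $\|\zeta_i\|_0=1$ and $M(u_i)\zeta_i\to0$ in $L^2$. A subsequence converges weakly in $L^2$ and strongly in $H^{-1}$. Its limit $\zeta$ is nonzero and satisfies $L(u_*)\zeta\in N\oplus\mathbb R$. By Theorem 2.2 it is smooth, which contradicts the injectivity of $M(u_*)$.

Let $f\in\mathcal X'$. By (3.2) and the Hahn–Banach theorem, there is $\zeta$ in the $L^2$ closure of $\mathcal X'$ with $\langle\zeta,M\psi\rangle=\langle f,\psi\rangle$ for all $\psi\in\mathcal X'$. Then $L\zeta-f\in N\oplus\mathbb R$. So $\zeta$ is smooth and $M\zeta=f$.

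*Step 3: the tame estimate.* Let $M\zeta=f$ and $|\alpha|=s\ge1$. We apply (2.4) to $\partial^\alpha\zeta$, using
$$L\partial^\alpha\zeta=\partial^\alpha L\zeta-\sum_{0<\beta\le\alpha}\binom\alpha\beta L^{(\beta)}\partial^{\alpha-\beta}\zeta.$$
We estimate the terms with $|\beta|=1$ by (2.5) and the others by (3.1). This yields
$$\|\zeta\|_s\le C_s\Big(\|f\|_s+\|\zeta\|_{s-1/2}+\sum_{i=2}^s(1+|\eta|_{r+i})\|\zeta\|_{s+1-i}\Big).$$
By interpolation, the sum is at most a constant times $\|\zeta\|_{s-1}+(1+|\eta|_{r+s+1})\|\zeta\|_0$. Absorbing the intermediate norms and using (3.2), we find
$$\|M(u)^{-1}f\|_s\le C_s\big(\|f\|_s+(1+|\eta|_{r+s+1})\|f\|_0\big)$$
on a neighborhood independent of $s$. The resolvent identity then shows that $M(u)^{-1}f$ is continuous in $(u,f)$.

The space $\mathcal X'$ is a tame direct summand of $C^\infty(\mathbb T^2)$. The Nash–Moser theorem therefore applies to $(w,z,p)\mapsto((1-\Pi)F(z+w,p),z,p)$, and this completes the proof. ∎

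Proposition 3.1 reduces (2.2) to the equation $\Pi F(z+w(z,p),p)=0$. The $z$-derivative of its left-hand side is the *Schur complement*
$$\Pi L\Pi-\Pi LM^{-1}(\Pi_0-\Pi)L\Pi,\tag{3.3}$$
which is symmetric. Theorem 2.2 and Proposition 3.1 also hold, with the same proofs, for functions of $\theta_1\in\mathbb T$ alone. In that setting $\Sigma$ is empty whenever $V_1\cdot k_1$ has no zeros.

We call a state *planar* if $\eta$ depends only on $\theta_1$. From now on we choose the axes so that $k_1=(k,0)$ with $k>0$, and a prime denotes $\partial_{x_1}$.

**Lemma 3.2.** *Consider a planar state with $U_j=(c_j,W_j)$ and $c_1c_2\ne0$.*

(a) *We have $V_j=(v_j(\theta_1),W_j)$, and $v_j$ has no zeros. The functions $v_j$, $a$ and $F$ do not depend on $W_1,W_2,k_2$.*

(b) *We have $L(f(\theta_1)e^{in\theta_2})=(L_nf)e^{in\theta_2}$. Each $L_n$ is self-adjoint with domain $H^1(\mathbb T)$, is bounded below, and has compact resolvent.*

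(c) *If $W_1=W\neq0$ and $W_2=\kappa W$, then $\Sigma$ lies over the points where $v_2/v_1=\kappa$, and there*
$$\tau=\sqrt{\rho_1\rho_2}\;v_1^2\,\Big|\Big(\frac{v_2}{v_1}\Big)'\Big|\,\frac{|W|}{\sqrt{W^2+v_1^2(1+\eta'^2)}}.\tag{3.4}$$

(d) *If* (H) *holds, then $L_n$ is invertible for all large $|n|$, locally uniformly in the state.*

*Proof.* The current $W_j$ does not enter the kinematic condition, and it adds only a constant to the Bernoulli condition. The stream function of the flow in the $(x_1,y)$-plane is harmonic and constant on each boundary of the layer. The two constants differ because $c_j\ne0$. Hopf's lemma gives $v_j\ne0$, which proves (a).

The operator $L$ commutes with translations in $\theta_2$. By (B), $L_n$ is a symmetric pseudodifferential operator on the circle with positive principal symbol $(\rho_1v_1^2+\rho_2v_2^2)|\xi_1|$. This proves (b).

On $\Sigma$ the vector $\xi$ is a multiple of $(-W,v_1)$, and $[V_1,V_2]=(v_1v_2'-v_2v_1',0)$. This gives (c). Finally, (d) follows from (2.4), since $\|fe^{in\theta_2}\|_{-1}\le|n|^{-1}\|f\|_0$. ∎

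We write $\operatorname{ind}$ for the number of negative eigenvalues. We shall use repeatedly the analytic Fredholm theorem: a real-analytic family of Fredholm operators on an interval which is invertible at one point is invertible off a discrete set.

**Lemma 3.3.** *Let $(\eta,p(t))$ be a smooth path of states as in Lemma 3.2, with $\eta\in\mathcal X$, and let* (H) *hold at $t_*$. Assume that each $L_n(t)$, $n\ge1$, is invertible in a punctured neighborhood of $t_*$, and let $j_n$ be the jump of $\operatorname{ind}L_n(t)$ across $t_*$. Then*
$$N':=\Big\{\zeta\in\mathcal X:\ \int\zeta\,d\theta_2=0,\ L(t_*)\zeta=0\Big\}$$
*is finite-dimensional. The Schur complement $S(t)$ on $N'$ of the restriction of $L(t)$ to the modes $n\neq0$ is invertible for $t\ne t_*$ close to $t_*$, and its index jumps by $\sum_{n\ge1}j_n$.*

*Proof.* By Lemma 3.2(d), only finitely many of the kernels $K_n=\ker L_n(t_*)$ are nontrivial. Each $L_n(t)$ commutes with the antilinear involution $f(\theta_1)\mapsto\overline{f(-\theta_1)}$. The space $N'$ is spanned by the functions $\operatorname{Re}(fe^{in\theta_2})$, with $n\ge1$ and $f\in K_n$ fixed by this involution. So $S(t)$ is a real form of the direct sum of the Schur complements $S_n(t)$ of $L_n(t)$ on $K_n$.

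By completing the square, the form of $L_n(t)$ is congruent to the direct sum of $S_n(t)$ and the compression of $L_n(t)$ to $K_n^\perp$. This compression is invertible near $t_*$, so its index is constant. The assertion follows. ∎

At $\eta=0$ and $U_1=U_2=U$, the operator $L$ acts on the frequencies $\xi\ne0$ as multiplication by
$$d(\xi,U)=g'\Big(\frac{(U\cdot\xi)^2}{\omega(\xi)^2}-1\Big),\qquad\omega(\xi):=\sqrt{\frac{g'|\xi|}{\rho_1\coth(h_1|\xi|)+\rho_2\coth(h_2|\xi|)}}.$$
As functions of $|\xi|$, the frequency $\omega$ is strictly increasing and $\omega/|\xi|$ is strictly decreasing. We can now state the main result.

**Theorem 3.4.** *Let $\rho_1>\rho_2>0$ and $h_1,h_2>0$ be arbitrary.*

(i) *For every period lattice, problem (2.1) has smooth, genuinely three-dimensional solutions with $U_1=U_2$ which are periodic with respect to that lattice. They can be chosen with arbitrarily small amplitude.*

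(ii) *Define $U^0$ by $U^0\cdot k_i=\omega(k_i)$, $i=1,2$. Assume that $U^0$ is not parallel to $k_1$ and that*
$$|m\,\omega(k_1)+n\,\omega(k_2)|\ne\omega(mk_1+nk_2)\qquad\text{for all }m,n\in\mathbb Z\setminus\{0\}.\tag{3.5}$$
*Then there are $\varepsilon_0>0$, a countable and relatively closed set $\mathcal E\subset(0,\varepsilon_0)$, an open set $\mathcal O\subset\mathbb R^2$ containing $((0,\varepsilon_0)\setminus\mathcal E)\times\{0\}$, and a smooth map*
$$\mathcal O\ni(\varepsilon,\delta)\mapsto(\eta,U)\in\mathcal X\times\mathbb R^2$$
*whose values solve (2.1) with $U_1=U_2=U$ and satisfy*
$$2\langle\eta,\cos\theta_1\rangle=\varepsilon,\qquad2\langle\eta,\cos\theta_2\rangle=\delta.$$
*These waves are genuinely three-dimensional for $\delta\ne0$. Every solution in $\mathcal X\times\mathbb R^2$ sufficiently close to $(\eta,U)(\varepsilon,0)$ is planar or belongs to this family. As $\varepsilon\to0$, uniformly in $\theta$,*
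$$\eta(\varepsilon,0)=\varepsilon\cos\theta_1+O(\varepsilon^2),\qquad\partial_\delta\eta(\varepsilon,0)=\cos\theta_2+O(\varepsilon),\qquad U(\varepsilon,0)=U^0+O(\varepsilon).$$

**Remark 3.5.** Condition (3.5) excludes exact resonances only. Fix $|k_1|$ and $|k_2|$. For $mn\ne0$, the length $|mk_1+nk_2|$ is strictly monotone in the angle between $k_1$ and $k_2$. Moreover, $U^0$ is parallel to $k_1$ for at most one angle in $(0,\pi)$. So the hypotheses of (ii) hold for all but countably many angles.

*Proof of Theorem 3.4.* We prove (ii) first. Write $k_2=(\mu,\ell)$, $U=(c,W)$ and $U^0=(c^0,W^0)$. Then $\ell\ne0$, $c^0=\omega(k_1)/k$ and $W^0\ne0$. By (3.5) and the monotonicity of $\omega/|\xi|$, the only zeros of $d(\cdot,U^0)$ in the dual lattice are $\pm k_1$ and $\pm k_2$.

*Step 1: planar waves.* We apply the one-dimensional version of Proposition 3.1 at the flat state, with $N=\mathbb R\cos\theta_1$. It gives a map $w^0(\varepsilon,c)=O(\varepsilon^2)$, smooth with values in $C^\infty(\mathbb T)$, such that
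$$F(\varepsilon\cos\theta_1+w^0(\varepsilon,c),p)=\varepsilon f^0(\varepsilon,c)\cos\theta_1,\qquad f^0(0,c)=d(k_1,U).$$
The planar problem is elliptic, so the analytic implicit function theorem applies in $C^r(\mathbb T)$. Hence $w^0$ is also analytic with values in $C^r$, and $f^0$ is analytic.

Since $\partial_cf^0(0,c^0)\ne0$, the equation $f^0=0$ defines an analytic function $c(\varepsilon)$. This gives planar waves $\eta_\varepsilon=\varepsilon\cos\theta_1+O(\varepsilon^2)$, which solve (2.2) with $U=(c(\varepsilon),W)$ for every $W$. Let $L_n(\varepsilon,W)$ be the associated operators. They are analytic in $(\varepsilon,W)$ with values in $\mathcal L(H^1,L^2)$.

*Step 2: an oblique neutral mode.* The kernel of $L_1(0,W^0)$ consists of the constants. Let $e(\varepsilon,W)$ be the Schur complement of $L_1(\varepsilon,W)$ on the constants. It is a real-valued analytic function with $e(0,W)=d(k_2,(c^0,W))$. In particular,
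$$e(0,W^0)=0,\qquad\partial_We(0,W^0)=2g'\ell/\omega(k_2)\ne0.$$
So $e=0$ defines an analytic function $W(\varepsilon)$. Let $u_\varepsilon$ be the state with profile $\eta_\varepsilon$ and $U=(c(\varepsilon),W(\varepsilon))$.

We choose $\varepsilon_0$ so small that $W$, $\partial_cf^0$ and $\partial_We$ do not vanish at $u_\varepsilon$ for $|\varepsilon|<\varepsilon_0$. We also require that the compressions of $L_0$ and $L_1$ used in these two steps remain invertible there.

*Step 3: condition* (H). Solving the kinematic problem to first order gives
$$v_j=c^0-s_j\varepsilon c^0k\coth(kh_j)\cos\theta_1+\big(c(\varepsilon)-c^0\big)+O(\varepsilon^2).$$
Hence, in every $C^s$ norm,
$$\frac{v_2}{v_1}=1+\varepsilon\gamma\cos\theta_1+O(\varepsilon^2),\qquad\gamma:=k\big(\coth(kh_1)+\coth(kh_2)\big).$$
For small $\varepsilon$, the even function $(v_2/v_1-1)/\varepsilon$ therefore has exactly two zeros. They are simple, lie near $\pm\pi/2$, and depend smoothly on $\varepsilon$. By (3.4) and $a=g'+O(\varepsilon)$, the common value of $\tau/a$ at these zeros is a smooth function of $\varepsilon\ge0$, and
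$$\frac\tau a=A\varepsilon+O(\varepsilon^2),\qquad A:=\frac{\sqrt{\rho_1\rho_2}\,\gamma k\,(c^0)^2|W^0|}{g'|U^0|}>0.$$
After decreasing $\varepsilon_0$, this function is strictly increasing. Thus $u_\varepsilon$ satisfies (H) for all $\varepsilon\in(0,\varepsilon_0)$ outside a sequence tending to zero.

*Step 4: higher harmonics.* For $n\ge2$, the family $L_n(\varepsilon,W(\varepsilon))$ is analytic on $(-\varepsilon_0,\varepsilon_0)$ and invertible at $\varepsilon=0$. It is therefore invertible off a discrete set. Let $\mathcal E$ consist of those $\varepsilon\in(0,\varepsilon_0)$ for which (H) fails or one of these operators is not invertible. This set is countable.

Let $\varepsilon_*\in(0,\varepsilon_0)\setminus\mathcal E$ and $N=\operatorname{span}\{\cos\theta_1,\cos\theta_2\}$. Expansion in $\theta_2$ shows that $M(u_{\varepsilon_*})$ is injective: we use Step 2 for $|n|\le1$ and the definition of $\mathcal E$ for $|n|\ge2$. Hence Proposition 3.1 applies.

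In particular, $M(u_\varepsilon)$ remains injective for $\varepsilon$ near $\varepsilon_*$. As in Lemma 3.3, a nontrivial kernel of some $L_n$ with $n\ge2$ would produce one for $M$. Together with Step 3, this shows that $\mathcal E$ is relatively closed.

*Step 5: the bifurcation equations.* Near $u_{\varepsilon_*}$ we have reduced the problem to
$$\eta=\varepsilon\cos\theta_1+\delta\cos\theta_2+w(\varepsilon,\delta,c,W),\qquad F_i:=2\langle F,\cos\theta_i\rangle=0,\quad i=1,2.$$
Local uniqueness gives $w(\varepsilon,0,c,W)=w^0(\varepsilon,c)$. At $\delta=0$ we therefore have $F_1=\varepsilon f^0(\varepsilon,c)$ and $F_2=0$. So $F_2=\delta\widetilde F_2$ with $\widetilde F_2$ smooth, and (3.3) shows that
$$\widetilde F_2(\varepsilon,0,c(\varepsilon),W)=e(\varepsilon,W).$$

At $u_{\varepsilon_*}$, the Jacobian of $(F_1,\widetilde F_2)$ with respect to $(c,W)$ is triangular. Its diagonal entries $\varepsilon_*\partial_cf^0$ and $\partial_We$ are nonzero. The implicit function theorem gives $U=U(\varepsilon,\delta)$, together with the uniqueness assertion.

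By uniqueness, the local families agree near the axis $\delta=0$. Taking a locally finite cover of $(0,\varepsilon_0)\setminus\mathcal E$ and shrinking the ranges of $\delta$, we glue them into one family on an open set $\mathcal O$. The expansions follow from Steps 1 and 2, since $\partial_\delta\eta(\varepsilon,0)=\operatorname{Re}(fe^{i\theta_2})$, where $f=1+O(\varepsilon)$ spans the kernel of $L_1(\varepsilon,W(\varepsilon))$. This proves (ii).

*Step 6: arbitrary lattices.* Let $k_1,k_2$ be any basis of the dual lattice, and set $c^0=\omega(k_1)/k$. Put
$$\omega_m:=\omega(k_2+mk_1),\qquad\alpha_m^\pm:=mc^0k\mp\omega_m.$$
The mode $m$ lies in the kernel of $L_1(0,W)$ exactly when $-(c^0\mu+W\ell)$ equals $\alpha_m^+$ or $\alpha_m^-$. As $|m|\to\infty$ we have $\omega_m\to\infty$ and $\alpha^\pm_{m+1}-\alpha^\pm_m\to c^0k$.

We claim that, for infinitely many $m>0$, the number $\alpha_m^+$ differs from every other member of the two sequences. If not, then for each large $m$ there is a large $m'$ with $\alpha_m^+=\alpha_{m'}^-$. Comparing increments shows that $m-m'$ is eventually constant. This contradicts $(m-m')c^0k=\omega_m+\omega_{m'}\to\infty$.

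Choose such an $m$ for which the corresponding $W$ is nonzero, and replace $k_2$ by $k_2+mk_1$. Then $W^0\ne0$ and $\ker L_1(0,W^0)$ consists of the constants. These are the only consequences of the hypotheses of (ii) used in Steps 1–3, so those steps remain valid.

Next choose $W'$ such that all $L_n(0,W')$, $n\ge1$, are invertible. This excludes only countably many values. For all but countably many $\varepsilon\in(0,\varepsilon_0)$, every $L_n(\varepsilon,W')$, $n\ge1$, is invertible and $u_\varepsilon$ satisfies (H). Fix such an $\varepsilon$. Each family $W\mapsto L_n(\varepsilon,W)$ is then invertible off a discrete set, so the jumps $j_n$ at $W(\varepsilon)$ are defined.

We have $j_1=\pm1$ because $\partial_We\ne0$, and $j_n=0$ for large $n$. Let $n_*$ be the largest $n$ for which $j_n$ is odd, and replace $k_2$ by $n_*k_2$. This does not affect (H), and the functions we consider are still periodic with respect to the original lattice. After this replacement, $\sum_{n\ge1}j_n$ is odd.

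We apply Proposition 3.1 with $N=\mathbb R\cos\theta_1\oplus N'$, where $N'$ is the space in Lemma 3.3. We keep the coefficient $\varepsilon$ of $\cos\theta_1$ fixed and denote the $N'$-component by $z$. Since $\varepsilon\partial_cf^0\ne0$, the $\cos\theta_1$-equation can be solved for $c=c(z,W)$. There remains an equation $G(z,W)=0$ in $N'$.

For $z=0$ the reduced profile is planar, so the $N'$-component of $F$ vanishes for all nearby $c$ and $W$. It follows that $G(0,W)=0$ and $\partial_zG(0,W)=S(W)$. By Lemma 3.3, $\det S(W)$ changes sign at $W(\varepsilon)$. The homotopy invariance of the Brouwer degree gives zeros $(z_i,W_i)\to(0,W(\varepsilon))$ with $z_i\ne0$.

The corresponding profiles have a nonzero Fourier coefficient at $k_1$ and another at a vector not parallel to $k_1$. They are genuinely three-dimensional, which proves (i). ∎

## 4. Three-dimensional waves near planar waves of arbitrary amplitude

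In this section $\eta_*\in\mathcal X$ is any nonconstant planar solution with $U_j=(c_j,0)$ and $c_1c_2\ne0$. It need not be small. We call it *nondegenerate* if $\partial_\eta F$ is injective on the planar elements of $\mathcal X$. Along an analytic curve of planar waves this property holds either nowhere or off a discrete set.

We add currents along the crests and take a rectangular lattice:
$$U_1=(c_1,W),\qquad U_2=(c_2,\kappa W),\qquad k_2=(0,\ell),\quad\ell>0.\tag{4.1}$$
By Lemma 3.2(a), $\eta_*$ is still a solution. For $\kappa=1$ we have merely changed the frame of reference.

**Theorem 4.1.** *Let $\eta_*$ be nondegenerate, and let $\kappa$ be a regular value of $v_2/v_1$. There is $W_0>0$ such that the following holds for every $W\in(0,W_0)$, with the possible exception of a sequence tending to zero. There exist $\ell_*>0$ and genuinely three-dimensional solutions $\eta_i\in\mathcal X$ of (2.2), with parameters (4.1) and $\ell=\ell_i$, such that*
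$$\ell_i\to\ell_*,\qquad\eta_i\to\eta_*\quad\text{in }C^\infty(\mathbb T^2).$$

By Sard's theorem almost every $\kappa$ is admissible. Letting $W\to0$, we see that every nondegenerate planar wave is a limit of genuinely three-dimensional waves whose currents converge to its own. If the slip $v_2-v_1$ has only simple zeros, we may take $\kappa=1$. The three-dimensional waves then have exactly the mean shear of the planar wave, which may be zero.

Let $\mathcal A(\ell,W)$ denote the operator $L_1$ for the parameters (4.1). Then $L_n=\mathcal A(n\ell,W)$ for $n\ge1$. We first examine the case $W=0$.

**Proposition 4.2.** *There are $0<\ell_-<\ell_+$ such that $\mathcal A(\ell_-,0)$ and $\mathcal A(\ell_+,0)$ are invertible and have different indices.*

*Proof.* At a critical point of $\eta_*$, formula (2.3) and the Bernoulli condition give
$$a=g'+2(Q-g'\eta_*)\eta_*''.$$
If $Q\ge g'\min\eta_*$, then $a\ge g'$ at a minimum point. Otherwise $a\ge g'$ at a maximum point. In either case $a\ge g'/2$ on some interval $I$.

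The quadratic form of $\mathcal A(\ell,0)$ is
$$q_\ell(f)=\sum_j\rho_j\,r_j^\ell\big((v_jf)'\big)-\langle af,f\rangle.$$
Here, by Dirichlet's principle,
$$r_j^\ell(\sigma)=\max_\varphi\Big\{2\operatorname{Re}\langle\sigma,\varphi|_{y=\eta_*}\rangle-\iint\big(|\varphi_{x_1}|^2+|\varphi_y|^2+\ell^2|\varphi|^2\big)\Big\},$$
where the integral is over one period of the planar layer and is normalized by the period. For $\sigma\ne0$, this quantity is strictly decreasing in $\ell$. By the trace inequality, it is $O(\ell^{-1}\|\sigma\|_0^2)$ as $\ell\to\infty$.

On any fixed finite-dimensional space of smooth functions supported in $I$, the form $q_\ell$ is therefore negative definite for large $\ell$. Hence $\operatorname{ind}\mathcal A(\ell,0)\to\infty$.

Now let $\ell<\tilde\ell$, and let $f$ belong to the nonpositive spectral subspace of $\mathcal A(\ell,0)$. Then $q_{\tilde\ell}(f)\le q_\ell(f)\le0$. If both inequalities are equalities, then $(v_jf)'=0$ for $j=1,2$ and $\mathcal A(\ell,0)f=0$. So $f$ is a multiple of $1/v_1$ and $af=0$, which forces $f=0$. Consequently
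$$\operatorname{ind}\mathcal A(\tilde\ell,0)\ge\operatorname{ind}\mathcal A(\ell,0)+\dim\ker\mathcal A(\ell,0).$$
All indices are finite, so each bounded interval contains only finitely many $\ell$ with a nontrivial kernel. The proposition follows. ∎

*Proof of Theorem 4.1.* Choose $W_0$ so that $\mathcal A(\ell_\pm,W)$ remain invertible for $|W|<W_0$. Their indices are then unchanged.

Since $\kappa$ is a regular value, the equation $v_2/v_1=\kappa$ has finitely many solutions on the circle. At each of them $a$ is independent of $W$. By (3.4), $\tau$ is positive there, is strictly increasing in $W>0$, and tends to zero with $W$. So (H) holds for all $W\in(0,W_0)$ except at most a sequence tending to zero. Condition (H) does not involve $\ell$. We fix an admissible $W$.

By the analytic Fredholm theorem, the set of $\ell$ for which $\mathcal A(\ell,W)$ is not invertible has no accumulation point in $(0,\infty)$. Lemma 3.2(d), applied uniformly for $\ell\in[1,2]$, shows that this set is bounded above. The index changes between $\ell_-$ and $\ell_+$, so there is a largest number $\ell_*$ across which it jumps. For the path with parameter $\ell$ near $\ell_*$, we thus have $j_1\ne0$ and $j_n=0$ for all $n\ge2$.

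By nondegeneracy, the space $N'$ of Lemma 3.3 is the whole kernel of $\partial_\eta F$ in $\mathcal X$. Proposition 3.1, with $N=N'$, reduces (2.2) to a smooth equation $G(z,\ell)=0$ in $N'$, where $G(0,\ell)=0$. By (3.3), $\partial_zG$ is symmetric at every point. Hence $G(\cdot,\ell)$ is a gradient on a ball about the origin. By Lemma 3.3, the origin is a nondegenerate critical point for $\ell\ne\ell_*$ close to $\ell_*$, and its Morse index differs on the two sides of $\ell_*$.

For a smooth family of gradient maps in finite dimensions, such a change of the Morse index implies bifurcation [5]. Indeed, otherwise the origin would be a uniformly isolated critical point, and its Conley index would not depend on $\ell$. We obtain zeros $(z_i,\ell_i)\to(0,\ell_*)$ with $z_i\ne0$.

The associated solutions $\eta_i$ converge to $\eta_*$ in $C^\infty(\mathbb T^2)$. They depend on $\theta_2$, because their projections onto $N'$ are nonzero. Since $\eta_*$ is nonconstant, for large $i$ they also have a nonzero Fourier coefficient at a nonzero multiple of $k_1$. They are therefore genuinely three-dimensional. ∎
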